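# Directed isoperimetry by oriented transport: the conjectures of Ferreira Pinto and Ohta

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ferreira Pinto's conjecture that the $L^1$ distance of a function on $[0,1]^n$ to the monotone functions is at most a universal constant times $\int|\nabla^-u|_2$. The optimal constant is $1/2$. This follows from a sharp directed Gaussian isoperimetric inequality, valid for every uniformly log-concave measure and every convex cone of directions. The proof treats the order as a limit of non-reversible Finsler metrics and uses a transport estimate that does not depend on the reversibility. The same estimate proves Ohta's conjecture that the sharp Lévy–Gromov–Milman inequality holds on non-reversible Finsler manifolds.

## 1. Results

Throughout, $|\cdot|$ is the Euclidean norm and $a_\pm=\max\{\pm a,0\}$.

### 1.1 Distance to monotonicity

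For $u:[0,1]^n\to\mathbb R$, let $d_p(u)$ be the $L^p$ distance from $u$ to the coordinatewise nondecreasing functions. Let $\nabla^-u=\min\{\nabla u,0\}$, taken coordinatewise. Motivated by monotonicity testing, Ferreira Pinto [F1, Conjecture 1.8] conjectured that
$$d_1(u)\lesssim\int|\nabla^-u|\,dx$$
for Lipschitz $u$, with a constant independent of $n$. This is the directed form of an inequality of Bobkov and Houdré [BH]. To our knowledge, the best previous results are the following.

- The inequality holds with the $\ell^1$ norm of $\nabla^-u$ [F1]. This gives the conjecture up to a factor $\sqrt n$.
- The $L^2$ analogue $d_2(u)^2\lesssim\int|\nabla^-u|^2$ holds [F2].
- On the discrete cube, the analogue holds for Boolean functions [KMS, PRW]. For real-valued functions it is known up to a factor $\sqrt{\log n}$ [CCRSW].

**Theorem A.** For every $n$ and every Lipschitz $u:[0,1]^n\to\mathbb R$,
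$$d_1(u)\le\frac12\int_{[0,1]^n}|\nabla^-u|\,dx .$$
The constant $1/2$ is optimal for every $n$.

The proof needs neither coordinates nor a product measure. Let $C\subset\mathbb R^n$ be a closed convex cone. Let $\mathcal M_C$ be the set of Lipschitz functions $g$ with $g(x)\le g(y)$ whenever $y-x\in C$. Put
$$|\nabla_C^-u|=\max\{-\nabla u\cdot v:\ v\in C,\ |v|\le1\}.$$
For the positive orthant this is $|\nabla^-u|$.

Let $\Phi$ be the standard normal distribution function and $I=\Phi'\circ\Phi^{-1}$. Let $c_p$ be the best constant in $\inf_c\|v-c\|_p\le c_p\|v'\|_p$ for Lipschitz $v$ on the Gaussian line. Thus $c_2=1$.

**Theorem B.** Let $\mu=e^{-U}dx$ be a probability measure, where $U:\mathbb R^n\to\mathbb R$ and $U-|x|^2/2$ is convex. Let $u$ be Lipschitz.

(a) For every $\theta\in(0,1)$,
$$\inf_{g\in\mathcal M_C}\int\big[(1-\theta)(u-g)_++\theta(u-g)_-\big]d\mu\le\frac{\theta(1-\theta)}{I(\theta)}\int|\nabla_C^-u|\,d\mu .$$
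In particular, $\inf_{g\in\mathcal M_C}\|u-g\|_{L^1(\mu)}\le\sqrt{\pi/2}\int|\nabla^-_Cu|\,d\mu$.

(b) For $1<p<\infty$,
$$\inf_{g\in\mathcal M_C}\|u-g\|_{L^p(\mu)}\le c_p\,\big\||\nabla^-_Cu|\big\|_{L^p(\mu)}.$$

For the standard Gaussian measure, all these constants are optimal for every $C\ne\{0\}$.

Taking $C=\mathbb R^n$, $u\to1_A$ and $\theta=\mu(A)$ in (a) recovers the Gaussian isoperimetric inequality in the form of Bakry and Ledoux [BL]. We do not address the real-valued question on the discrete cube.

### 1.2 The Lévy–Gromov inequality without reversibility

By a *Finsler space* $(M,F,m)$ we mean a connected, forward and backward complete, smooth Finsler $n$-manifold without boundary, with a smooth positive probability measure. Its distance $d$ may be asymmetric. A function $\varphi$ is *1-Lipschitz* if $\varphi(y)-\varphi(x)\le d(x,y)$. Put
$$A_\varepsilon=\{y:\inf_{x\in A}d(x,y)<\varepsilon\},\qquad m^+(A)=\liminf_{\varepsilon\downarrow0}\frac{m(A_\varepsilon\setminus A)}{\varepsilon}.$$

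We recall Milman's sharp Riemannian profile [M1, M2]. For $N=\infty$, let $J_H(r)=e^{Hr-Kr^2/2}$. For finite $N$, let $J_H=j^{N-1}$, where
$$(N-1)j''+Kj=0,\qquad j(0)=1,\qquad j'(0)=\tfrac{H}{N-1},$$
and $j$ is set to zero beyond its first zero on either side. When $N\le0$ we read $0^{N-1}=\infty$. Then
$$\mathcal I_{K,N,D}(\theta)=\inf_{H,a,b}\ \max\Big\{\frac{\theta}{\int_{-a}^0J_H},\ \frac{1-\theta}{\int_0^bJ_H}\Big\}.\tag{1}$$
Here $H\in\mathbb R$, $a,b>0$ and $a+b=D$, with $a=b=\infty$ if $D=\infty$.

Suppose that $\mathrm{Ric}_N\ge K$ and $\operatorname{diam}M\le D$. Ohta [O1] proved
$$m^+(A)\ge\Lambda^{-1}\,\mathcal I_{K,N,D}(m(A)),\qquad \Lambda=\sup_{v\neq0}\frac{F(-v)}{F(v)},$$
extending the reversible case of Cavalletti and Mondino [CM]. He conjectured that $\Lambda^{-1}$ can be removed [O2, §6.1], and treated the case $K>0$, $N=D=\infty$ by heat flow [O3]. Assouline [As, §6.4] has a comparison for general Lagrangians, stated with a different, one-sided model profile. The sharp results of Manini [Man] and Kristály [Kr] concern infinite volume and $K=0$.

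**Theorem C.** Let $(M,F,m)$ be a Finsler space with $n\ge2$, $\mathrm{Ric}_N\ge K$ and $\operatorname{diam}M\le D$. Here $K\in\mathbb R$, $N\in(-\infty,0]\cup[n,\infty]$ and $D\in(0,\infty]$, and $\Lambda=\infty$ is allowed.

(a) Every Borel set $A$ with $m(A)=\theta\in(0,1)$ satisfies
$$m^+(A)\ge\mathcal I_{K,N,D}(\theta).$$

(b) Let $D=\infty$, and let either $K=N-1>0$ or $(K,N)=(1,\infty)$. Let $\eta$ be the probability density proportional to $\sin^{N-1}t\,1_{(0,\pi)}$ or to $e^{-t^2/2}$, respectively. If equality holds in (a), then, up to a null set, $A$ is a sublevel set of a 1-Lipschitz function with law $\eta$. Conversely, these sublevel sets give equality. For $N<\infty$, such functions are exactly the functions $d(x,\cdot)$ with $\max d(x,\cdot)=\pi$.

For $N=\infty$, rigidity in the reversible case is due to Mai [Mai].

**Corollary D.** If $n\ge2$ and $\mathrm{Ric}_N\ge K>0$ with $N\in[n,\infty)$, $N>2$, then for $2<p\le\frac{2N}{N-2}$ and Lipschitz $u$,
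$$\frac{\|u\|_p^2-\|u\|_2^2}{p-2}\le\frac{N-1}{KN}\int F^*(du)^2\,dm .$$

Ohta [O4] obtained this for $p\le2(N+1)/N$ and slightly beyond.

### 1.3 The idea

Our estimate resembles Kristály's argument [Kr, §3]. He integrates by parts against an optimal transport field $X$ and uses only the one-sided inequality $-du(X)\le F^*(-du)F(X)$. Transport is never measured backwards, so $\Lambda$ does not appear.

An estimate that is uniform in $\Lambda$ survives the limit $\Lambda\to\infty$. In that limit a Finsler metric can encode an order, since
$$\varepsilon|v|+L\operatorname{dist}(v,C)$$
makes motion along $C$ free as $\varepsilon\to0$.

We use optimal transport with the linear cost, where Kristály uses the quadratic one. The transport field then lies along the needles of Klartag [Kl] and Ohta [O1]. It points forwards, and its size has a sharp one-dimensional bound. The negative of the Kantorovich potential converges to the monotone function we need.

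## 2. Oriented needles

A *$(K,N)$-needle* is a positive continuous probability density $h$ on an open interval that satisfies, in the sense of distributions,
$$(N-1)\big(h^{1/(N-1)}\big)''+Kh^{1/(N-1)}\le0,$$
or $(\log h)''\le-K$ if $N=\infty$. We extend $h$ by zero. For $f\in L^1(h)$ with $\int fh=0$, the *flux* of $f$ is
$$G(t)=\int_{-\infty}^tfh=-\int_t^\infty fh .$$

A *ray* of a 1-Lipschitz function $\varphi$ is a maximal nonconstant unit-speed geodesic $\gamma$ with $\varphi(\gamma(t))=t$. Its length is at most $\operatorname{diam}M$.

**Proposition 1.** Let $(M,F,m)$ be a Finsler space with $\mathrm{Ric}_N\ge K$, where $N\in(-\infty,0]\cup[n,\infty]$ and $N\ne1$. Suppose that
$$\int f\,dm=0,\qquad\int|f|\,\big(1+d(x_0,\cdot)+d(\cdot,x_0)\big)\,dm<\infty .$$
Let $\varphi$ maximize $-\int f\varphi\,dm$ among 1-Lipschitz functions; a maximizer exists by Arzelà–Ascoli. Let $T$ be the set of points lying on exactly one ray. Then:

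1. $f=0$ a.e. outside $T$, and $m|_T=\int m_\gamma\,d\mathfrak q(\gamma)$ for a measure $\mathfrak q$ on the set of rays.
2. For a.e. $\gamma$ we have $m_\gamma=\gamma_\#(h_\gamma dt)$, where $h_\gamma$ is a $(K,N)$-needle, and $\int f\,dm_\gamma=0$.
3. For a.e. $\gamma$, the flux $G_\gamma$ of $f\circ\gamma$ is nonnegative.

*Proof.* Parts 1 and 2 are [O1, Theorems 1.1 and 1.2], where the needle condition is written in its three-point form.

For part 3, Kantorovich duality [V, Theorem 5.10] gives a coupling $\pi$ of $f_+m$ and $f_-m$ such that $\varphi(y)-\varphi(x)=d(x,y)$ for $\pi$-a.e. $(x,y)$. Almost surely $x$ and $y$ are distinct points of $T$. The function $\varphi$ increases at unit rate along a minimal geodesic from $x$ to $y$. Hence $x$ and $y$ lie on the same ray, with $x$ first.

Let $E$ be a measurable set of rays and $c\in\mathbb Q$. Let $S$ be the set of points of $T\cap\{\varphi<c\}$ whose ray belongs to $E$. Then
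$$\int_EG_\gamma(c)\,d\mathfrak q=\int_Sf\,dm=\int\big(1_S(x)-1_S(y)\big)\,d\pi\ge0 .$$
So for a.e. $\gamma$ we have $G_\gamma\ge0$ on $\mathbb Q$, and then everywhere by continuity. ∎

The flux is the transport density of Evans and Gangbo [EG], and part 3 also appears in Assouline's needle theorem [As]. We combine it with two lemmas.

**Lemma 2.** Suppose that $G\ge0$, that $v$ is locally Lipschitz, and that $fv\in L^1(h)$. Then
$$\int fvh\le\int G\,(v')_- .$$

*Proof.* If $v$ is bounded, then
$$\int_a^bfvh=[Gv]_a^b-\int_a^bGv'\le[Gv]_a^b+\int G\,(v')_-,$$
and $G$ tends to $0$ at both ends of the interval. In general, truncate $v$, which does not increase $(v')_-$, and use dominated convergence. ∎

**Lemma 3.** Let $h$ be a $(K,N)$-needle of length at most $D$, and let $\int fh=0$.

(a) If $-\theta\le f\le1-\theta$ and $\mathcal I_{K,N,D}(\theta)>0$, then
$$G\le\frac{\theta(1-\theta)}{\mathcal I_{K,N,D}(\theta)}\,h .$$

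(b) If $K>0$, $N=\infty$, $1<p<\infty$ and $p'=p/(p-1)$, then
$$\|G/h\|_{L^{p'}(h)}\le K^{-1/2}c_p\|f\|_{L^{p'}(h)}.$$

*Proof.* Fix $t$ in the interval, and let $H$ be the right derivative of $\log h$ at $t$. Sturm comparison gives
$$h(t+r)\le h(t)J_H(r)\qquad(r\in\mathbb R).\tag{2}$$
For $N=\infty$ this is immediate. For finite $N$, put $k(r)=h(t+r)^{1/(N-1)}$. The quantity $(N-1)(k'j-kj')$ is nonincreasing while $j>0$, and it vanishes at $0+$. So $h(t+r)/J_H(r)$ is largest at $r=0$. If $N>1$, this forces the needle to end no later than a zero of $j$. If $N\le0$, then $J_H=\infty$ beyond such a zero.

(a) Choose $a,b$ as in (1) so that the needle lies in $[t-a,t+b]$. The two expressions for $G$ give
$$
\begin{aligned}
G(t)&\le(1-\theta)\int_{-\infty}^th\le(1-\theta)\,h(t)\int_{-a}^0J_H,\\
G(t)&\le\theta\int_t^\infty h\le\theta\,h(t)\int_0^bJ_H .
\end{aligned}\tag{3}
$$
Take the smaller bound and use (1).

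Before proving (b), we evaluate (1) for the two models $\eta$ of Theorem C(b). Let $V$ be the distribution function of $\eta$, and define $z$ by $(\log\eta)'(z)=H$. Then $J_H(r)=\eta(z+r)/\eta(z)$, so
$$\int_{-\infty}^0J_H=\frac{V(z)}{\eta(z)},\qquad\int_0^\infty J_H=\frac{1-V(z)}{\eta(z)}.\tag{4}$$
By strict log-concavity, the first quantity is strictly increasing in $z$ and the second is strictly decreasing. The infimum in (1) is therefore attained exactly when $V(z)=\theta$, and $\mathcal I_{K,N,\infty}=\eta\circ V^{-1}$. By scaling, $\mathcal I_{K,\infty,\infty}=\sqrt K\,I$.

(b) Apply (a) with $\theta=\int_{-\infty}^th$ and $f=1_{(-\infty,t)}-\theta$. This gives $h(t)\ge\sqrt K\,I(\theta)$. So the increasing map that sends the standard Gaussian to $h$ is $K^{-1/2}$-Lipschitz. Hence
$$\inf_c\|v-c\|_{L^p(h)}\le K^{-1/2}c_p\|v'\|_{L^p(h)}.$$
Now let $\psi$ be bounded with compact support in the interval, and let $v'=\psi$. For every $c$ we have $\int G\psi=-\int f(v-c)h$. Therefore
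$$\Big|\int G\psi\Big|\le K^{-1/2}c_p\|f\|_{L^{p'}(h)}\|\psi\|_{L^p(h)},$$
and (b) follows by duality. ∎

## 3. Proofs of Theorems B and A

### Proof of Theorem B

Let $R(w)=\int[(1-\theta)w_++\theta w_-]\,d\mu$ on $L^1(\mu)$ in case (a), and let $R(w)=\|w\|_{L^p(\mu)}$ in case (b). Put $\delta=\inf_{g\in\mathcal M_C}R(u-g)$, and let $B$ be the right-hand side of the claimed inequality. We must show that $\delta\le B$. Let $L$ be a Lipschitz constant of $u$.

**Step 1: duality.** The functional $R$ is continuous and sublinear, and $u-\mathcal M_C$ is convex. By the Hahn–Banach theorem in its Mazur–Orlicz form, there is a linear functional, dominated by $R$, that is at least $\delta$ on $u-\mathcal M_C$. Represent it by a function $f$, so that
$$\int f(u-g)\,d\mu\ge\delta\qquad\text{for all }g\in\mathcal M_C.\tag{5}$$
In case (a) we have $-\theta\le f\le1-\theta$. In case (b) we have $\|f\|_{L^{p'}(\mu)}\le1$. Since $\mathcal M_C$ contains all constants, $\int f\,d\mu=0$. Since $\mu$ has Gaussian tails, $\int|f|(1+|x|)\,d\mu<\infty$.

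**Step 2: a Finsler metric adapted to the cone.** Fix $\varepsilon\in(0,1)$. The function $L\operatorname{dist}(\cdot,C)$ is sublinear. By the usual smoothing of support functions [S, §3.4], there is a sublinear function $P$, smooth away from $0$, with $|P(v)-L\operatorname{dist}(v,C)|\le\varepsilon|v|/2$. Then $F=P+\frac32\varepsilon|\cdot|$ is a smooth, strongly convex Minkowski norm, and
$$\varepsilon|v|+L\operatorname{dist}(v,C)\le F(v)\le2\varepsilon|v|+L\operatorname{dist}(v,C).\tag{6}$$
Its geodesics are straight lines, and $d(x,y)=F(y-x)$.

Let $m$ be the probability measure proportional to $e^{-\varepsilon|x|^2/2}dx$. The Finsler space $(\mathbb R^n,F,m)$ has $\mathrm{Ric}_\infty(v)=\varepsilon|v|^2\ge0$. Put $\rho=d\mu/dm$, and apply Proposition 1 to $f\rho$ with $(K,N)=(0,\infty)$. We obtain a potential $\varphi_\varepsilon$, normalized by $\varphi_\varepsilon(0)=0$, and log-concave needles for $m$.

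Reparametrize each ray by *Euclidean* arclength, keeping its orientation:
$$\gamma(t)=x_\gamma+te_\gamma,\qquad|e_\gamma|=1 .$$
Multiply its density by $\rho\circ\gamma$, normalize, and absorb the normalizing factor into $\mathfrak q$. This gives a disintegration
$$\mu|_T=\int\gamma_\#(h_\gamma dt)\,d\mathfrak q'(\gamma).$$
The function $\log\rho+(1-\varepsilon)|x|^2/2$ is concave. Hence $h_\gamma$ is a $(1-\varepsilon,\infty)$-needle, however asymmetric $F$ is. With respect to $h_\gamma$, the function $f\circ\gamma$ has mean zero and flux $G_\gamma\ge0$.

**Step 3: the one-sided estimate.** Along $\gamma$, the potential has derivative $F(e_\gamma)$. Let $e'$ be the Euclidean projection of $e_\gamma$ onto $C$. Then $|e'|\le1$ and $|e_\gamma-e'|=\operatorname{dist}(e_\gamma,C)$.

By Rademacher's theorem and the disintegration, $u$ is differentiable at a.e. point of a.e. ray. At such a point, (6) gives
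$$
\begin{aligned}
\frac{d}{dt}(u+\varphi_\varepsilon)(\gamma(t))&=\nabla u\cdot e'+\nabla u\cdot(e_\gamma-e')+F(e_\gamma)\\
&\ge-|\nabla_C^-u|-L\operatorname{dist}(e_\gamma,C)+F(e_\gamma)\ \ge\ -|\nabla^-_Cu| .
\end{aligned}
$$
By Lemma 2, with all functions evaluated along $\gamma$,
$$\int f\,(u+\varphi_\varepsilon)\,h_\gamma\,dt\le\int G_\gamma\,|\nabla^-_Cu|\,dt .$$
In case (a), bound $G_\gamma$ by Lemma 3(a) and integrate over $\gamma$. In case (b), use Hölder's inequality and Lemma 3(b) on each ray, and then Hölder's inequality in $\gamma$. Since $f=0$ a.e. outside $T$, both cases give
$$\int f\,(u+\varphi_\varepsilon)\,d\mu\le(1-\varepsilon)^{-1/2}B.\tag{7}$$

**Step 4: the limit.** By (6),
$$\varphi_\varepsilon(y)-\varphi_\varepsilon(x)\le2\varepsilon|y-x|+L\operatorname{dist}(y-x,C).$$
So the functions $\varphi_\varepsilon$ are $(L+2)$-Lipschitz for the Euclidean metric. Along some sequence $\varepsilon\to0$, the functions $-\varphi_\varepsilon$ converge locally uniformly to a Lipschitz function $g$. The displayed inequality gives $g(x)\le g(y)$ when $y-x\in C$. Thus $g\in\mathcal M_C$.

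Dominated convergence in (7) yields $\int f(u-g)\,d\mu\le B$. By (5), $\delta\le B$.

**Optimality.** Let $\mu$ be Gaussian, let $e\in C$ be a unit vector, and let $u=\psi(x\cdot e)$ with $\psi$ nonincreasing. Then $|\nabla^-_Cu|=|\psi'|$.

Averaging $g\in\mathcal M_C$ over $e^\perp$ gives a nondecreasing function $\bar g(x\cdot e)$. By Jensen's inequality, this does not increase $R(u-g)$. Some constant lies between $\psi$ and $\bar g$ at every point, and replacing $\bar g$ by it does not increase $R$ either. Thus $\delta=\inf_cR(u-c)$.

For (a), let $\psi$ approach $1_{(-\infty,\Phi^{-1}(\theta))}$ through steep linear ramps. Both sides tend to $\theta(1-\theta)$.

For (b), nonincreasing functions suffice in the definition of $c_p$. Indeed, if $\psi'=-|v'|$, then $|\psi-\psi(t_0)|\ge|v-v(t_0)|$ for every $t_0$, and the best constant approximation to $\psi$ is one of its values. ∎

### Proof of Theorem A

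The map $\Psi(x)=(\Phi(x_1),\dots,\Phi(x_n))$ is an order isomorphism from $\mathbb R^n$ to $(0,1)^n$. It sends Gaussian measure to Lebesgue measure. Since $0<\Phi'\le(2\pi)^{-1/2}$,
$$|\nabla^-(u\circ\Psi)|\le(2\pi)^{-1/2}\,|\nabla^-u|\circ\Psi .$$
Apply Theorem B(a) to $u\circ\Psi$, with $\theta=1/2$ and $C$ the positive orthant. This gives
$$\inf_{g\in\mathcal M_C}\|u-g\circ\Psi^{-1}\|_1\le\sqrt{\frac\pi2}\cdot\frac1{\sqrt{2\pi}}\int|\nabla^-u|\,dx=\frac12\int|\nabla^-u|\,dx .$$
Each $g\circ\Psi^{-1}$ is monotone on the open cube. Truncating it to the range of $u$ does not increase the distance, and a bounded monotone function extends monotonically to the closed cube.

For optimality, let $u=u(x_1)$ be a steep ramp approximating $1_{\{x_1<1/2\}}$. Then $\int|\nabla^-u|=1$. Put $f=\operatorname{sign}(\frac12-x_1)$. Every integrable monotone $g$ has $\int fg\le0$, so
$$\|u-g\|_1\ge\int f(u-g)\ge\int fu\longrightarrow\tfrac12 .\qquad∎$$

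The same argument with Theorem B(b) gives $d_p(u)\le(2\pi)^{-1/2}c_p\||\nabla^-u|\|_p$ for $1<p<\infty$. For $p=2$ this is the inequality of [F2] for Lipschitz functions, with the explicit constant $1/(2\pi)$.

## 4. Proofs of Theorem C and Corollary D

### Proof of Theorem C(a)

We may assume that $\mathcal I:=\mathcal I_{K,N,D}$ is positive at $\theta$ and that $m^+(A)<\infty$. In particular $m(\overline A)=m(A)$. Put $W=\theta(1-\theta)/\mathcal I(\theta)$.

Let $f$ be as in Proposition 1, with $-\theta\le f\le1-\theta$, and let $v$ be bounded and locally Lipschitz. The rays have forward speed one, so $((v\circ\gamma)')_-\le F^*(-dv)$ almost everywhere. Lemmas 2 and 3(a) give
$$\int fv\,dm\le W\int F^*(-dv)\,dm.\tag{8}$$

Take $v_\varepsilon=(1-d(A,\cdot)/\varepsilon)_+$. Then $F^*(-dv_\varepsilon)\le\varepsilon^{-1}1_{A_\varepsilon\setminus A}$ a.e., and $v_\varepsilon\to1_{\overline A}$. Hence
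$$\int_Af\,dm\le W\,m^+(A).$$

Exhaust $M$ by compact sets $\Omega_k$, and set
$$f_k=a_k(1-\theta)1_{A\cap\Omega_k}-b_k\theta\,1_{\Omega_k\setminus A}.$$
Choose $a_k,b_k\in(0,1]$, tending to $1$, so that $\int f_k\,dm=0$ for large $k$. These functions are admissible, and $\int_Af_k\,dm\to\theta(1-\theta)$. Thus $\theta(1-\theta)\le W\,m^+(A)$, which is the claim. ∎

### Proof of Theorem C(b)

Suppose that $m^+(A)=\mathcal I(\theta)$.

**Step 1: the function $f=1_A-\theta$ is admissible.** If $N<\infty$, then $M$ is compact and $\operatorname{diam}M\le\pi$ by the Bonnet–Myers theorem [O5].

If $N=\infty$, let $\beta(r)$ be the measure of the forward ball of radius $r$ about $x_0$. Part (a) gives $\beta'\ge I(\beta)\ge c(1-\beta)$ for a.e. large $r$, with $c>0$. So $d(x_0,\cdot)$ has exponential tails. The reverse metric has the same curvature bound, so the same holds for $d(\cdot,x_0)$.

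Apply Proposition 1 to $f$. Since $f$ never vanishes, $m(T)=1$ and $\mathfrak q$ is a probability measure. Also $m_\gamma(A)=m_\gamma(\overline A)=\theta$ for a.e. $\gamma$.

**Step 2: almost every needle is a translate of $\eta$.** Choose $\varepsilon_k\to0$ realizing $m^+(A)$, and put
$$p_\gamma=\liminf_k\frac{m_\gamma(A_{\varepsilon_k}\setminus A)}{\varepsilon_k},\qquad w_\gamma=\sup\frac{G_\gamma}{h_\gamma}\le W .$$
Lemma 2, applied to $v_{\varepsilon_k}\circ\gamma$, gives $\theta(1-\theta)\le w_\gamma p_\gamma$. Hence $p_\gamma\ge\mathcal I(\theta)$. Fatou's lemma gives $\int p_\gamma\,d\mathfrak q\le\mathcal I(\theta)$. So $p_\gamma=\mathcal I(\theta)$ and $w_\gamma=W$ for a.e. $\gamma$.

Fix such a ray, with left endpoint $\alpha\ge-\infty$. The right derivative $H(t)$ of $\log h_\gamma$ is nonincreasing, and
$$0\le\frac{G_\gamma(t)}{h_\gamma(t)}\le\int_0^{t-\alpha}e^{-H(t)r}\,dr .$$
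The right side tends to $0$ as $t\downarrow\alpha$. This is clear if $\alpha$ is finite. If $\alpha=-\infty$, then $N=\infty$ and $H(t)\to+\infty$. The right endpoint is treated in the same way. So $G_\gamma/h_\gamma$ attains the value $W$ at an interior point $t_0$.

By (3) and (4), the parameter $z$ at $t_0$ satisfies $V(z)=\theta$, and all four inequalities in (3) are equalities. Consequently $f\circ\gamma=1-\theta$ a.e. before $t_0$, and $f\circ\gamma=-\theta$ a.e. after $t_0$. Moreover (2) is an equality. With $c_\gamma=t_0-V^{-1}(\theta)$, we obtain
$$h_\gamma=\eta(\cdot-c_\gamma),\qquad A=\{\varphi<c_\gamma+V^{-1}(\theta)\}\quad m_\gamma\text{-a.e.}$$

**Step 3: the translations agree.** Let $\sigma(s)=m(\varphi<s)=\int V(s-c_\gamma)\,d\mathfrak q$, and choose $s$ with $\sigma(s)=1/2$. Set $\mathcal I(0)=\mathcal I(1)=0$. Since $\{\varphi<s\}_\varepsilon\subset\{\varphi<s+\varepsilon\}$, part (a) gives
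$$\mathcal I\Big(\int V(s-c_\gamma)\,d\mathfrak q\Big)\le\sigma'(s)=\int\mathcal I\big(V(s-c_\gamma)\big)\,d\mathfrak q .$$
The profile $\mathcal I$ is strictly concave, because $\mathcal I'\circ V=(\log\eta)'$. By the equality case of Jensen's inequality, $V(s-c_\gamma)=1/2$ for a.e. $\gamma$. So $c_\gamma$ is a.e. constant. After subtracting this constant, $\varphi$ has law $\eta$ and $A=\{\varphi<V^{-1}(\theta)\}$ a.e.

Conversely, if a 1-Lipschitz $\varphi$ has law $\eta$, then $m^+(\{\varphi<s\})\le\eta(s)=\mathcal I(V(s))$, so equality holds.

**Step 4: the case $N<\infty$.** By the Bishop–Gromov inequality [O5], every forward or backward ball of radius $r$ has measure at least $V(r)$.

If a 1-Lipschitz $\varphi$ has law $\eta$, then its range is $[0,\pi]$. Choose $x$ with $\varphi(x)=0$. Then $\varphi\le d(x,\cdot)$, while $m(d(x,\cdot)<r)\ge V(r)=m(\varphi<r)$ for all $r$. Hence $\varphi=d(x,\cdot)$.

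Conversely, suppose that $d(x,y)=\pi$. The sets $\{d(x,\cdot)<r\}$ and $\{d(\cdot,y)<\pi-r\}$ are disjoint, and their measures are at least $V(r)$ and $1-V(r)$. So $d(x,\cdot)$ has law $\eta$. ∎

Equality occurs for every finite value of $\Lambda$. Take the Zermelo metric on the unit sphere with a rotational Killing wind of speed less than $1$, and the normalized round measure. It has $\mathrm{Ric}_n=n-1$, and its forward balls are rotated round balls of the same radius; see [BRS] and [Kr, §6.1].

### Proof of Corollary D

Scale so that $K=N-1$, and let $u$ be nonconstant with $F^*(du)\le L$. For $s\in(\min u,\max u)$, put
$$\theta(s)=m(u\le s),\qquad E_k(s)=\int_{\{u\le s\}}F^*(du)^k\,dm .$$
Apply (8) with $f=1_{\{u\le s\}}-\theta(s)$ and $v=\min\{1,(s+\varepsilon-u)_+/\varepsilon\}$, and let $\varepsilon\to0$. This gives $E_1'\ge\mathcal I(\theta)$ a.e. Also $E_1'\le L\theta'$ and, by Cauchy–Schwarz, $(E_1')^2\le E_2'\theta'$ a.e.

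The increasing function $r=V^{-1}\circ\theta$ therefore has $r'=\theta'/\mathcal I(\theta)\ge1/L$ a.e. Its generalized inverse $u^*$ is Lipschitz on $[0,\pi]$, and has the same law under $\eta$ as $u$ has under $m$. By the area formula,
$$\int_0^\pi|(u^*)'|^2\eta=\int\frac{\mathcal I(\theta)^2}{\theta'}\,ds\le\int E_2'\,ds\le\int F^*(du)^2\,dm .$$
It remains to apply to $u^*$ the sharp one-dimensional inequality [BGL, §6.8]
$$\|v\|_{L^p(\eta)}^2-\|v\|_{L^2(\eta)}^2\le\frac{p-2}{N}\int_0^\pi|v'|^2\eta,\qquad2<p\le\frac{2N}{N-2}.\qquad∎$$
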